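\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\Gr}{\on{Gr}}\nc{\Bun}{\on{Bun}}\nc{\Av}{\on{Av}}\nc{\Hom}{\on{Hom}}
\nc{\RHom}{\on{RHom}}\nc{\Spd}{\on{Spd}}\nc{\BC}{\on{BC}}\nc{\IC}{\on{IC}}
\nc{\RG}{R\Gamma_c}\nc{\Ga}{\mathbb G_a}\nc{\OO}{\mathbb O}\nc{\KK}{\mathbb K}
\nc{\FF}{\mathbb F}\nc{\XX}{\mathbb X}\nc{\DD}{\mathbb D}
\nc{\D}{\mathcal D}\nc{\W}{\mathcal W}\nc{\PP}{\mathcal P}\nc{\Y}{\mathcal Y}
\nc{\V}{\mathcal V}\nc{\E}{\mathcal E}\nc{\cO}{\mathcal O}\nc{\cL}{\mathcal L}
\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\al}{\alpha}\nc{\ol}{\overline}
\nc{\Ql}{\ol{\mathbb Q}_\ell}\nc{\tbox}{\mathbin{\widetilde\boxtimes}}

\title[Whittaker patterns over local fields]{Whittaker patterns for arbitrary
reductive groups and on the Fargues--Fontaine curve}
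\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The Casselman--Shalika formula says that the Hecke operator attached to an
irreducible representation of the dual group carries the simplest spherical
Whittaker function to one that lives on a single double coset. Frenkel,
Gaitsgory and Vilonen \cite{FGV} explained this by a theorem about sheaves. For a
split group over $\FF_q((t))$, they showed that the category of $\ell$-adic
Whittaker sheaves is semi-simple and that its irreducible objects are clean. Their
proof takes place on Drinfeld's compactification of the stack of $N$-bundles on a
projective curve.

In this paper we remove the hypotheses on the group and on the field. Let $G$ be
any connected reductive group over a local field of equal or mixed characteristic.
Wild ramification and residue characteristic $2$ are allowed. We show that the
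Whittaker category attached to a parahoric subgroup is semi-simple, with clean
irreducible objects, \emph{if and only if} the parahoric is special. For special
parahorics we determine the category, the Hecke action and the associated
exponential sums, with rational, integral and modular coefficients. A special case
is the conjecture of Iyengar, Lin and Zou \cite{ILZ} on split $p$-adic groups.

We then prove the global form of the theorem, on Drinfeld's compactification, for
the Fargues--Fontaine curve and every quasi-split group. As an application we
identify the images of the Whittaker sheaf on $\Bun_G$ under the Hecke operators
of all Weyl modules.

Section \ref{intr} describes the results and their relation to earlier work.

\section{Background and overview}\label{intr}

\ssec{The split case}

\sssec{} Let $G$ be split over $\FF_q((t))$, with maximal unipotent subgroup $N$
and a generic character $\chi$ of conductor zero. The spherical Hecke algebra has a
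basis $A_\la$ corresponding to the irreducible representations $V^\la$ of the dual
group $\check G$. The Whittaker module has a basis $\phi_\la$ of functions
supported on single double cosets. The Casselman--Shalika formula is the identity
$\phi_0\star A_\la=\phi_\la$.

Three geometric statements are proved in \cite{FGV}: semi-simplicity and cleanness
(Theorem 3 there), the sheaf version of this identity (Theorem 4), and a formula
for the cohomology of semi-infinite orbits (Theorem 1). Ng\^o and Polo \cite{NP}
gave a local proof of the basic case of the last one. The global category of
\cite{FGV} was later identified with the Iwahori--Whittaker category \cite{ABBGM},
and with the category of sheaves on the affine Grassmannian that are equivariant
under the loop group of $N$ \cite{Ga}.

\sssec{} Bezrukavnikov, Gaitsgory, Mirkovi\'c, Riche and Rider \cite{BGMRR}
extended the Iwahori--Whittaker statement to integral and modular coefficients.
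There are now motivic \cite{CHS} and Betti \cite{Sa} versions as well. All of these
concern split groups over a field of Laurent series.

For split groups in mixed characteristic and $\Ql$-coefficients, the case $\mu=0$
of Theorem \ref{cs} below is the main result of \cite{ILZ}. That paper conjectures
the case of general $\mu$ and announces a sequel on the Iwahori--Whittaker
equivalence for split groups. Hecke categories in the two characteristics are
compared in \cite{Ba,BC}. On the full affine flag variety, Iwahori--Whittaker
sheaves are studied in \cite{ALWY} in mixed characteristic, and in \cite{Ci} for
tamely ramified groups in equal characteristic.

\ssec{The general case}

\sssec{} Let $F$ be a complete discretely valued field whose residue field $k$ is
algebraically closed of characteristic $p$, for example the completed maximal
unramified extension of a local field. Let $G$ be a connected reductive group over
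$F$. It has a Borel subgroup $B=TN$. Put $\XX=X_*(T)_\Gamma$, where $\Gamma$ is the
Galois group of $F$.

A generic character $\chi$ of the loop group $LN$ singles out a special parahoric
subgroup $K_0$ (Sect.~\ref{chars}), which is $L^+G$ in the situation of \cite{FGV}.
Let $\PP$ be the category of $K_0$-equivariant perverse sheaves on $LG/K_0$, with
standard and costandard objects $J^\la_!$ and $J^\la_*$. The coefficients may be
rational, integral or modular. Let $S^\nu$ be the $LN$-orbit of $t^\nu$. If
$\mu+\nu$ is dominant, then $nt^\nu\mapsto\chi(t^\mu nt^{-\mu})$ defines a local
system $\chi_\mu$ on $S^\nu$.

\begin{thm}\label{cs}
Let $A\in\PP$ and $\mu,\nu\in\XX$, with $\mu+\nu$ dominant. The complex
$\RG(S^\nu,A\otimes\chi_\mu)$ is zero if $\mu$ is not dominant. If $\mu$ is
dominant, then
$$\RG(S^\nu,A\otimes\chi_\mu)[\langle2\rho,\nu\rangle]\simeq
\RHom_{D^b(\PP)}(J^\mu_!\star A,\,J^{\mu+\nu}_*)^\vee .$$
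In particular, with $\Ql$-coefficients the cohomology of $\IC_\la\otimes\chi_\mu$
lies in degree $\langle2\rho,\nu\rangle$, where it is
$\Hom(\IC_\mu\star\IC_\la,\IC_{\mu+\nu})$.
\end{thm}

Under the geometric Satake equivalence \cite{MV,Zh1,Ri,Zh2,vdH}, the last space is
$\Hom_{\check G^\Gamma}(V^\mu\otimes V^\la,V^{\mu+\nu})$.

\sssec{} Theorem \ref{cs} is a consequence of the first two of our three main
results.
\begin{itemize}
\item Theorem \ref{clean}: with rational coefficients, the Whittaker category of a
parahoric is semi-simple and clean exactly when the parahoric is special.
\item Theorem \ref{hecke}: for a special parahoric $K_x$ and any of our
coefficient rings, it is equivalent to the category of perverse sheaves on
$K_0\backslash LG/K_x$. Standard and costandard objects correspond.
\item Theorem \ref{ff}: on Drinfeld's compactification over the Fargues--Fontaine
curve, the basic Whittaker sheaf is clean. The Hecke functors of Weyl and dual Weyl
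modules carry it to the $!$- and $*$-extensions from the other strata. These
extensions agree up to bounded $\ell$-torsion. They agree exactly if and only if
the Weyl module is irreducible modulo $\ell$.
\end{itemize}
For groups that are ramified over $F$ we work with the two local models. We do not
construct Drinfeld's compactification for ramified group schemes on an algebraic
curve.

\sssec{} Several ideas in the proofs are borrowed. The parity argument, and the
passage from rational to integral coefficients, follow \cite{BGMRR}. The use of
Artin's theorem to prove exactness of averaging is from \cite{BBM,AB}. The
reduction to a statement about components of maximal dimension, and the use of an
auxiliary point of the curve, are from \cite{FGV}. The statement about components
is proved in \cite{FGV} by means of the crystals of \cite{BG}. We give a direct
argument, valid for every $G$, so that our local proofs use neither a curve nor the
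Satake equivalence.

To reach the Fargues--Fontaine curve we restate the local result without reference
to $\chi$, using the anti-spherical quotient of \cite{AB}, and move it along the
degeneration of \cite{FS}. The Kirillov model is used for a similar change of base
in \cite{CHS}. The substitute for the Artin--Schreier sheaf in this setting is due
to Ramero \cite{Ra}; see also \cite{AL}.

\ssec{Contents} Section \ref{orbits} describes orbits and characters. In
Sect.~\ref{sheaves} we state Theorems \ref{clean} and \ref{hecke}, which are proved
in Sects.~\ref{pfclean} and \ref{pfhecke}. Theorem \ref{ff} is stated in
Sect.~\ref{drinf} and proved in Sect.~\ref{pfff}. Section \ref{conj} contains the
proof of Theorem \ref{cs}.

\ssec{Notation and conventions} Schemes over $k$ are replaced by their
perfections. Fix a prime $\ell\ne p$. Let $\KK$ be the maximal unramified extension
of $\mathbb Q_\ell$, with ring of integers $\OO$ and residue field $\FF$. On a
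scheme of finite type, sheaves over these rings are obtained from a finite
extension of $\mathbb Z_\ell$ by extension of scalars. Results over $\KK$ imply the
same results over $\Ql$.

Outside Sects.~\ref{drinf} and \ref{pfff}, the coefficient ring $\La$ is $\KK$,
$\OO$ or $\FF$. Functors are derived, $\DD$ is Verdier duality, and
$(-)^\vee=\RHom_\La(-,\La)$. We ignore Tate twists until Sect.~\ref{frob}.

\section{Orbits and characters}\label{orbits}

\ssec{Parahoric subgroups}

\sssec{} We recall some Bruhat--Tits theory \cite{BT}. The walls in the reduced
apartment of $T$ are described by a reduced root system $\Sigma$, the
\'echelonnage system. If $s$ is a special point, they are the hyperplanes
$\al(v-s)=n$ with $\al\in\Sigma$ and $n\in\mathbb Z$. A point $v$ is special if and
only if all $\al(v-s)$ are integers. The positive roots are those belonging to $N$,
the simple ones are denoted $\al_i$, and $\rho,\check\rho$ are the half-sums of the
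positive roots and coroots. Each $\al$ has a root subgroup $U_\al$, which need not
be commutative.

Let $K_v\subset LG$ be the parahoric subgroup of a point $v$, and $K_v^+$ its
pro-unipotent radical. Put
$$T_0=LT\cap K_v,\quad U_{\al,v}=LU_\al\cap K_v,\quad N_v=LN\cap K_v,\quad
N_v^+=LN\cap K_v^+.$$
We orient the apartment so that $U_{\al,v}$ depends only on
$\lceil\al(v-s)\rceil$ and shrinks, with quotient $\Ga$, when this integer grows by
one. The group $N_v$ is the product of the $U_{\al,v}$ with $\al>0$, and $K_v$ is
generated by $T_0$ and all the $U_{\al,v}$. The groups $K_v\cap K_{v'}$ are
connected. The group $T(F)/T_0=\XX$ acts by translations, and $t^\la$ denotes a
representative of $\la$. Let $\mathsf T\subset T_0$ be the $k$-torus of
Teichm\"uller points of the maximal split subtorus of $T$.

\sssec{} For any point $x$, the quotient $\Gr_x=LG/K_x$ is ind-projective
\cite{PR,Ri,Zh2,BS}. Its points coming from the normalizer of $T$ will be called
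\emph{fixed points}. A fixed point $\la$ determines a point of the apartment,
denoted by the same letter, and its stabilizer is $K_\la$. The fixed points of one
connected component form an orbit of the affine Weyl group. If $x$ is special, the
set of all fixed points is a torsor under $\XX$.

Every orbit of the Iwahori subgroup of an alcove contains one fixed point $\la$. It
is an affine space, whose dimension is the number of walls strictly separating
$\la$ from the alcove. Every $LN$-orbit also contains one fixed point. The orbit
$S^\la=LN\cdot\la$ is the set attracted to $\la$ by a regular dominant cocharacter
of $\mathsf T$. As $N_v\la$ is a $\mathsf T$-stable open neighborhood of $\la$ in
its closure, we have
\begin{equation}\label{attr}
S^\la\cap\ol{N_v\la}=N_v\la .
\end{equation}
Any bounded part of $S^\la$ lies in $N_v^+\la$ for sufficiently antidominant $v$.

\ssec{Generic characters}\label{chars}

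\sssec{} Let $\xi:N\to\Ga$ be an $F$-homomorphism that becomes, over a separable
closure, the sum of the simple root coordinates of a pinning. A \emph{generic
character} $\chi$ is the pull-back under $\xi$ of a non-trivial multiplicative rank
one local system on $L\Ga$ that is trivial on some lattice. Artin--Schreier--Witt
theory provides such local systems, and their monodromy has $p$-power order on
bounded subgroups.

The character $\chi$ is non-trivial on each $LU_{\al_i}$ and trivial on the other
root subgroups. So there is a unique special point $z$ such that $\chi$ is trivial
on $N_z^+$ and non-trivial on every $U_{\al_i,z}$. Multiplicative local systems on
$\Ga$ are linear pull-backs of a fixed Artin--Schreier sheaf. Hence $\chi|_{N_z}$
is the pull-back of that sheaf under $f=\sum f_i$, where $f_i$ is a coordinate on
the $i$-th simple root group of $N_z/N_z^+$.

\emph{We choose the origin of the apartment so that $z=-\check\rho$.} The origin is
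special, and this defines $K_0$. Note that $N_0\subset N_z^+$ and
\begin{equation}\label{kernel}
U_{\al_i,0}=\ker(f_i:U_{\al_i,z}\to\Ga).
\end{equation}

\sssec{} Put $I^+=N_zK_z^+$, and extend $f$ and $\chi$ to $I^+$ trivially on
$K_z^+$. This is the pro-unipotent radical of an Iwahori subgroup of $K_z$. Let
$I'\subset K_z$ be the opposite Iwahori subgroup, so that $I'\cap LN=N_z^+$.

A fixed point $\la$ is \emph{relevant} if $\al_i(\la-z)>0$ for all $i$. If it is
not relevant, then it is fixed by some $U_{\al_i,z}$. If it is relevant, the Iwahori
factorization gives
$$X^\la:=I^+\la=N_z\la\subset S^\la,\qquad I'\la=N_z^+\la,$$
\begin{equation}\label{dim}
\dim X^\la=\sum_{\al>0}\lceil\al(\la-z)\rceil=\dim I'\la+|\Sigma^+|.
\end{equation}
In this case $\chi$ descends to local systems on $X^\la$ and $S^\la$, again denoted
$\chi$. Moreover $K_z\cap K_\la\subset I'$. The point $\la$ is the only relevant
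one in $K_z\la$, and $I'\la$ is the unique $I'$-orbit of least dimension there.

If $x$ is special, ``relevant'' means ``dominant''. The $K_0$-orbits on $\Gr_x$
are then $\Gr_x^\la=K_0\la$ with $\la$ dominant. The orbit $\Gr_x^\la$ has
dimension $d_\la=\langle2\rho,\la\rangle$ and contains $N_0\la$ as a dense open
subset.

\ssec{Averaging}

Let $U$ be a connected pro-unipotent subgroup of a parahoric, with a multiplicative
local system $\chi$, possibly trivial. A complex $M$ is $(U,\chi)$-equivariant if
$a^*M\simeq\chi\boxtimes M$, where $a$ is the action map. For $A$ with bounded
support put
$$\Av_U(A)=a_!(\chi\boxtimes A)[2\dim\ol U],$$
computed with a large finite-dimensional quotient $\ol U$ of $U$.

\sssec{\bf Lemma.}\label{av}
{\em (1) Let $Z$ be locally closed and $U$-stable, with a $(U,\chi)$-equivariant
rank one local system $\chi_Z$. Then
$$\RG(Z,\Av_U(A)\otimes\chi_Z^{-1})\simeq\RG(Z,A\otimes\chi_Z^{-1}).$$

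(2) Let $U'\subset U$ be a connected subgroup on which $\chi$ is non-trivial. Then
a $(U',\chi^{\pm1})$-equivariant complex has no cohomology with compact support. In
particular its stalks at $U'$-fixed points vanish, and $\Av_U$ kills $U'$-invariant
complexes.}

\begin{proof}
Part (1) follows from the projection formula and $\RG(\ol U,\La)=\La[-2\dim\ol U]$.
For (2), let $H$ be the cohomology in question. Pushing the equivariance
isomorphism forward to $U'$ gives $H\simeq\chi\otimes H$ as complexes on $U'$. But
$\chi\otimes H^j$ has no non-zero sections, since $\zeta-1$ is a unit for every
non-trivial $p$-power root of unity $\zeta$. For the last assertion, apply this to
the complex on $\ol U$ that computes a stalk of $\Av_U(A)$, with $U'$ acting by
right translations.
\end{proof}

\section{Sheaves}\label{sheaves}

\ssec{The Whittaker category}

\sssec{\bf Definition.} Let $\D_x\subset D^b_c(\Gr_x,\La)$ be the full triangulated
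subcategory of $(I^+,\chi)$-equivariant complexes. The \emph{Whittaker category}
$\W_x$ consists of the perverse sheaves in $\D_x$.

\sssec{} By Lemma \ref{av}, an object $M\in\D_x$ has zero stalks and costalks
outside the relevant orbits. On $X^\la$ it equals
$\chi\otimes m_\la(M)[\dim X^\la]$, where
$$m_\la(M)=\RG(X^\la,M\otimes\chi^{-1})[\dim X^\la].$$
Thus $M$ lies in perverse degrees $\le0$ if and only if all $m_\la(M)$ lie in
degrees $\le0$.

Let $\Delta_\la$ and $\nabla_\la$ be the $!$- and $*$-extensions of
$\chi[\dim X^\la]$ from $X^\la$. Since $X^\la$ is affine, they are perverse over a
field. By reduction modulo $\ell$, they are perverse and torsion-free over $\OO$.
We have
\begin{equation}\label{orth}
\RHom(M,\nabla_\la)=m_\la(M)^\vee .
\end{equation}
In particular $\RHom(\Delta_\mu,\nabla_\la)$ is $\La$ for $\mu=\la$ and zero
otherwise.

\begin{thm}\label{clean}
Let $\La=\KK$. For any point $x$ the following are equivalent.
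\begin{enumerate}
\item The point $x$ is special.
\item The category $\W_x$ is semi-simple.
\item The map $\Delta_\la\to\nabla_\la$ is an isomorphism for every relevant $\la$.
\end{enumerate}
\end{thm}

\ssec{Hecke functors}

\sssec{} Let $M$ be a complex on $\Gr_y$ and $A$ a $K_y$-equivariant complex on
$\Gr_x$. Their convolution $M\star A$ is the direct image of $M\tbox A$ under
$LG\times^{K_y}\Gr_x\to\Gr_x$. It takes $\D_y$ to $\D_x$ and commutes with
averaging and with duality. Let $\mu\in\Gr_y$ be relevant and let $\delta_\mu$ be
the skyscraper sheaf at $\mu$. Then
$\Delta_\mu=\Av_{N_z}(\delta_\mu)[-\dim X^\mu]$, so Lemma \ref{av} gives
\begin{equation}\label{stalk}
m_\nu(\Delta_\mu\star A)=
\RG(X^\nu,(\delta_\mu\star A)\otimes\chi^{-1})[\dim X^\nu-\dim X^\mu].
\end{equation}

\sssec{\bf Lemma.}\label{artin}
{\em Over a field, $\Delta_\mu\star(-)$ is left t-exact and $\nabla_\mu\star(-)$ is
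right t-exact. If $\Delta_\mu\star(-)$ is t-exact over $\FF$, it is t-exact over
$\OO$.}

\begin{proof}
The convolution map is isomorphic to the projection $\Gr_y\times\Gr_x\to\Gr_x$. Its
restriction to $X^\mu\times\Gr_x$ is affine, so Artin's theorem applies. Over
$\OO$, a complex is perverse and torsion-free exactly when its derived reduction
modulo $\ell$ is perverse. Torsion perverse sheaves are extensions of sheaves over
$\FF$. These two facts give the last assertion.
\end{proof}

\sssec{} Now let $x$ be special, and let $\PP_x$ be the category of
$K_0$-equivariant perverse sheaves on $\Gr_x$. Thus $\PP=\PP_0$. For the inclusion
$j_\la$ of $\Gr_x^\la$ put
$$J^\la_!={}^pH^0(j_{\la!}\La[d_\la]),\qquad J^\la_*={}^pH^0(j_{\la*}\La[d_\la]).$$
The base point of $\Gr_0$ is relevant, and we set $\Phi(A)=\Delta_0\star A$.

One can also work on the infinite-dimensional orbits $S^\la$. Form the limit, under
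$*$-restriction, of the stable $\infty$-categories $D^b_c(Z)$ over the bounded
closed subsets $Z\subset\Gr_x$. For dominant $\la$, let $\Psi^\la_{\rm loc}$ be the
extension by zero of $\chi[d_\la]$ from $S^\la$. Let $\D_x^{LN}$ be the stable
subcategory generated by these objects.

\begin{thm}\label{hecke}
Let $x$ be special, and let $\La$ be $\KK$, $\OO$ or $\FF$.
\begin{enumerate}
\item The functor $\Phi$ is t-exact. It takes $J^\la_!\to J^\la_*$ to
$\Delta_\la\to\nabla_\la$.
\item It induces equivalences $\PP_x\simeq\W_x$ and $D^b(\PP_x)\simeq\D_x$.
\item There is an equivalence $\D_x\simeq\D_x^{LN}$, commuting with convolution,
which takes $\Delta_\la$ to $\Psi^\la_{\rm loc}$.
\end{enumerate}
\end{thm}

\sssec{Remark.} It is necessary to allow $x\neq0$. For a ramified $SU_3$ the
building is a tree with two kinds of special vertices. At one kind the root group
of the reductive quotient comes from the center of $N$, on which $\chi$ is trivial.
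So $z$ is always of the other kind, and the origin, being adjacent to $z$, is
always of the first. Half of the special parahorics are therefore not of the form
$K_0$ for any $\chi$.

\section{Proof of Theorem \ref{clean}}\label{pfclean}

This section uses only the special point $z$ and the non-degenerate character $f$
of $I^+$. It applies to any such pair. We take $\La=\KK$.

The simple objects of $\W_x$ are the intermediate extensions $L_\la$. The objects
$\Delta_\la$ and $\nabla_\la$ are indecomposable, so (2) implies (3). The converse
follows from \eqref{orth}.

Let $\Delta^{\rm fin}$ be the standard object of the base point of $LG/I'$. By
\eqref{dim}, no relevant orbit has smaller dimension. Hence $\Delta^{\rm fin}$ is
clean.

\ssec{Special parahorics}

\sssec{} Call a complex \emph{even} if its ordinary cohomology sheaves vanish in
odd degrees. Let $q:LG/I'\to\Gr_v$ be the projection for a parahoric
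$K_v\supset I'$. Then $q^*$ and $q_*=q_!$ preserve even $(I^+,\chi)$-equivariant
complexes. For $q_*$ it suffices to consider $\chi$ on one relevant orbit. Its
direct image vanishes if the image orbit is irrelevant. Otherwise it is
$\chi[-2r]$, where $r$ is the dimension of the fibers, which are affine spaces.

Let $\la\in\Gr_x$ be relevant. A right translation identifies its component with
the neutral component of some $\Gr_v$ with $K_v\supset I'$. Write
$\la=s_1\cdots s_nv$ with a shortest word in the simple affine reflections, and let
$q_j$ be the $\mathbb P^1$-fibration belonging to $s_j$. Consider
$$M=q_*(q_n^*q_{n*})\cdots(q_1^*q_{1*})\Delta^{\rm fin}.$$
Up to a shift it is even. By the decomposition theorem it is a sum of shifted
simple perverse sheaves. It is supported on the closure of $K_z\la$, in which
$X^\la$ is open. It is non-zero on $X^\la$, because
$K_z\times^{I'}I'\la\to K_z\la$ is an isomorphism. So a shift of $L_\la$ is a
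summand of $M$.

It follows that the stalks of $L_\la$ lie in degrees congruent to $\dim X^\la$
modulo $2$. By duality, applied to $\chi^{-1}$, so do the costalks.

\sssec{} Let $x$ be special. Then $\dim X^\la=\langle2\rho,\la-z\rangle$. Fixed
points of one component differ by elements of the coroot lattice, so these
dimensions have constant parity on each component. Filtering by orbits, which are
affine spaces, we find $\Hom(L_\la,L_\mu[1])=0$. Thus (1) implies (2).

\ssec{Other parahorics}

Let $x$ be non-special. There is a fixed point $\la$, far inside the dominant
chamber, and a simple root $\al$ with $n<\al(\la-z)<n+1$ for an integer $n$. Let
$\mu$ be the reflection of $\la$ in the wall $\al(v-z)=n$. It is relevant, and
$\mu-z=s_\al(\la-z)+n\check\al$. Since $s_\al$ permutes the other positive roots,
\eqref{dim} gives
$$\dim X^\mu=\dim X^\la-(n+1)-n+2n=\dim X^\la-1.$$
The wall separates $\la$ from the alcove of $I'$. So $I'\mu$ is a divisor in the
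closure of $I'\la$.

Let $A$ be the intersection complex of that closure. For reasons of dimension, its
restriction to $K_z\mu$ is supported on $I'\mu$. There it is non-zero in degree
$-\dim I'\la$. The complex $\Delta^{\rm fin}\star A$ is perverse by Lemma
\ref{artin}, and by \eqref{stalk}
$$m_\mu(\Delta^{\rm fin}\star A)=\RG(I'\mu,A)[\dim I'\mu]$$
is non-zero in degree $-1$. So this object of $\W_x$ is not a sum of standard
objects, and (2) and (3) fail. \qed

\section{Computation of the Hecke action}\label{pfhecke}

In this section $x$ is special. The orbit $X^0\subset\Gr_0$ has the least dimension
among the relevant orbits, so $\Delta_0=\nabla_0$ for every $\La$. By Lemma
\ref{artin}, $\Phi$ is t-exact. Formula \eqref{stalk} reads
\begin{equation}\label{stalk0}
m_\mu(\Phi(j_{\la!}\La[d_\la]))=\RG(X^\mu\cap\Gr_x^\la,\chi^{-1})[d_\la+d_\mu].
\end{equation}

\ssec{Intersections of orbits}

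The following estimate is due to \cite{MV} in the split case. We include a proof,
since two different special parahorics are involved.

\sssec{\bf Lemma.}\label{mv}
{\em For dominant $\la$ and any $\mu$ we have
$\dim(S^\mu\cap\Gr_x^\la)\le\langle\rho,\la+\mu\rangle$.}

\begin{proof}
Choose a special point $z'$ so antidominant that $0$ and $\mu$ are relevant for
$z'$, and that the intersection lies in $N_{z'}^+\mu$. Form the Whittaker
categories over $\KK$ for $z'$ and any non-degenerate character. By Theorem
\ref{clean} and Lemma \ref{artin}, convolution with the new $\Delta_0$ is t-exact.
The new character is trivial on the intersection. So \eqref{stalk0} shows that
$\RG(S^\mu\cap\Gr_x^\la,\KK)$ lies in degrees $\le d_\la+d_\mu$.
\end{proof}

This proof works with any special point as the origin.

\sssec{\bf Proposition.}\label{comp}
{\em Let $\la\ne\mu$ be dominant, and let $Z$ be an irreducible component of
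$X^\mu\cap\Gr_x^\la$ of dimension $\langle\rho,\la+\mu\rangle$. Then $\chi$ is
non-trivial on every dense open subset of $Z$.}

\begin{proof}
The $f_i$ descend to functions on $X^\mu$. They are eigenfunctions of $\mathsf T$
with linearly independent characters, and $Z$ is $\mathsf T$-stable. Suppose some
$f_i$ is not identically zero on $Z$. Then neither is $f$. Choose a cocharacter of
$\mathsf T$ for which all $f_i$ have the same weight $m>0$. Along the orbit of a
general point of $Z$ we have $f=cs^m$ with $c\ne0$. The Artin--Schreier sheaf of
this function is non-trivial on every open subset of $\mathbb G_m$, as required.

It remains to rule out that all $f_i$ vanish on $Z$. Suppose they do. By
\eqref{attr} and Lemma \ref{mv}, $Z$ is a component of $S^\mu\cap\Gr_x^\la$. In
particular it is $N_0$-stable.

Fix $i$, and let $N^{(i)}$ be the product of the positive root subgroups other than
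$U_{\al_i}$. Let $H_i\subset K_0$ be generated by $T_0$ and $U_{\pm\al_i,0}$. This
is a parahoric subgroup of a Levi subgroup. It is connected, it normalizes
$LN^{(i)}$, and its big cell $\Omega=U_{\al_i,0}T_0U_{-\al_i,0}$ is open and dense.

By \eqref{kernel}, any point $g\in Z$ has the form $nu\mu$ with $n\in LN^{(i)}$ and
$u\in U_{\al_i,0}$. As $\mu$ is dominant, it is fixed by $T_0U_{-\al_i,0}$. Hence
$$hg=(hnh^{-1})(hu)\mu\in S^\mu\qquad\text{for all }h\in\Omega u^{-1}\subset H_i.$$
So the locally closed set $\{(h,g):hg\in S^\mu\}$ is dense in $H_i\times Z$, and is
therefore irreducible. It contains $\{1\}\times Z$. Its image is thus an
irreducible subset of $S^\mu\cap\Gr_x^\la$ containing $Z$, and so equals $Z$. It
follows that $H_i$ preserves $\ol Z$.

The $H_i$ contain $T_0$ and representatives of the simple reflections. Together
with $N_0$ they generate $K_0$. Hence $Z$ is dense in $\Gr_x^\la$, and it meets
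$N_0\la\subset S^\la$. This contradicts $\mu\ne\la$.
\end{proof}

\ssec{Proof of Theorem \ref{hecke}(1)}

The complex $\Phi(j_{\la!}\La[d_\la])$ is supported on the closure of
$N_zN_0\la=X^\la$. For $\mu=\la$ the intersection in \eqref{stalk0} is $N_0\la$, by
\eqref{attr}, so $m_\la=\La$. Looking in this way at an orbit that is open in the
support, we see that $\Phi$ kills no non-zero complex. In particular it is faithful
on $\PP_x$.

For $\mu\ne\la$, Lemma \ref{mv} puts \eqref{stalk0} in degrees $\le0$. In degree
$0$ we get the coinvariants of the generic monodromy on the components of dimension
$\langle\rho,\la+\mu\rangle$. These vanish by Proposition \ref{comp}. So the cone
of $\Delta_\la\to\Phi(j_{\la!}\La[d_\la])$ lies in negative perverse degrees, and
we obtain a surjection
$$\Delta_\la\twoheadrightarrow\Phi(J^\la_!).$$

Over $\KK$ it is an isomorphism, as $\Delta_\la$ is simple by Theorem \ref{clean}.
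Over $\OO$ its kernel is therefore torsion. It is zero because $\Delta_\la$ is
torsion-free. Applying ${}^pH^0(-\otimes^L_\OO\FF)$ gives the result over $\FF$.

By faithfulness $J^\la_!$ is torsion-free over $\OO$, so $\DD J^\la_!=J^\la_*$ for
all three rings. Duality now gives $\Phi(J^\la_*)\simeq\nabla_\la$. The canonical
maps correspond, since they are determined by their restrictions to $X^\la$. \qed

\ssec{Proof of Theorem \ref{hecke}(2)}

\sssec{\bf Step 1.} {\em On a bounded closed union $Z$ of $I^+$-orbits, every object of
$\W_x$ is a quotient of an object $P$ that is filtered by standard objects and
satisfies $\Hom(P,M[j])=0$ for $j>0$ and all $M\in\W_x$ supported on $Z$.}

This is the usual construction of projectives \cite{BGS}. The complexes in perverse
degrees $\le0$ are built by extensions from the $\Delta_\nu[n]$ with $n\ge0$. So it
suffices to cover each $\Delta_\la$, and to test the vanishing on $M=\Delta_\nu$.

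Let $X^\mu$ be open in $Z$. The object $\Delta_\mu$ has the required property. Let
$P'$ have it on $Z-X^\mu$. The cone of $\Delta_\mu\to\nabla_\mu$ lives on $Z-X^\mu$
in perverse degrees $\le0$, so $\Hom(P',\Delta_\mu[j])=0$ for $j\ge2$. Take for $P$
the extension of $P'$ by $\Delta_\mu^r$ defined by generators of
$\Hom(P',\Delta_\mu[1])$. This completes the induction.

In particular $D^b(\W_x)\simeq\D_x$.

\sssec{\bf Step 2.} {\em The functor $\Phi$ takes non-isomorphic simple objects to
non-isomorphic simple objects, and keeps non-split extensions between them
non-split.}

Over a field, $\Phi(\IC_\la)$ is the image of $\Delta_\la\to\nabla_\la$, which is
$L_\la$. Let $A$ be a non-split extension of $\IC_\la$ by $\IC_\mu$. One of the two
orbits lies in the boundary of the other. Otherwise $A$ would be the intermediate
extension of an equivariant, hence constant, local system. If $\Gr_x^\mu$ is in the
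boundary of $\Gr_x^\la$, then $A$ is a quotient of $J^\la_!$. So $\Phi(A)$ is a
quotient of $\Delta_\la$, which has a unique simple quotient. The other case is
dual.

Over $\OO$ the simple objects are those over $\FF$. An extension not killed by
$\ell$ keeps this property, by faithfulness.

\sssec{\bf Step 3.} {\em Every subobject $M\subset\Phi(A)$ is the image of a
subobject of $A$.}

First let $A$ have finite length, and argue by induction on the length. By passing
to quotients it suffices to treat simple $M$. Choose a simple $A_1\subset A$. If
$M\ne\Phi(A_1)$, induction applied to $A/A_1$ gives $A_2\subset A$ of length two
with $\Phi(A_2)=\Phi(A_1)\oplus M$. By Step 2, $A_2$ is semi-simple. As $\Phi$ is
fully faithful on semi-simple objects, $M$ comes from a subobject of $A_2$.

Now let $\La=\OO$ and let $A$ be arbitrary. By the case of $\KK$, there is
$A'\subset A$ with $A/A'$ torsion-free and $\Phi(A')\otimes\KK=M\otimes\KK$. Then
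$\ell^n\Phi(A')\subset M\subset\Phi(A')$ for some $n$. Apply the finite length case
to $A'/\ell^nA'$.

\sssec{} Step 3, applied to graphs of morphisms, shows that $\Phi$ is full. It also
shows that the essential image is closed under subquotients. Over $\KK$ we are done
by semi-simplicity. Over $\OO$, an object $P$ as in Step 1 is torsion-free, and
$P\otimes\KK$ is a sum of standard objects. So $P$ embeds in a sum of objects
$\Delta_\la=\Phi(J^\la_!)$. Every object of $\W_x$ is therefore in the essential
image. The case of $\FF$ follows by restricting to objects killed by $\ell$. \qed

\ssec{Proof of Theorem \ref{hecke}(3)}

Let $a:LN\times^{N_z}\Gr_x\to\Gr_x$ be the action map, and put
$$\Theta(M)=a_!(\chi\tbox M)[-\dim X^0].$$
The part of the support lying over a bounded set is bounded, so this is well
defined. The functor $\Theta$ commutes with convolution. Since
$LN\times^{N_z}X^\la=S^\la$, it takes $\Delta_\la$ to $\Psi^\la_{\rm loc}$.

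We check full faithfulness on maps into the generators $\Delta_0\star J^\la_!$. As
its support is proper, the kernel $J^\la_!$ has a dual for convolution, namely the
inverse image of $\DD J^\la_!$ under inversion. The resulting adjunctions commute
with $\Theta$. So it suffices to consider $\RHom(\Delta_\mu,\Delta_0)$ on $\Gr_0$.
By \eqref{orth} it is $\La$ for $\mu=0$ and zero otherwise.

On the other side, $S^0$ is the union of the affine spaces $N_v\cdot0$, with $v$
special and antidominant. So $\RHom(\Psi^0_{\rm loc},\Psi^0_{\rm loc})=\La$. A
dominant $\mu\ne0$ is not in the closure of $K_v\cdot0$, because $K_v\mu$ is a
different orbit of at least the same dimension. Hence $S^\mu$ misses these
closures, and $\RHom(\Psi^\mu_{\rm loc},\Psi^0_{\rm loc})=0$. \qed

\section{Drinfeld's compactification on the Fargues--Fontaine curve}\label{drinf}

\ssec{The setting}

\sssec{} Let $E$ be a non-archimedean local field of residue characteristic $p$,
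and $G$ a quasi-split reductive group over $E$. Fix $B=TN$, a homomorphism
$\xi:N\to\Ga$ over $E$ as in Sect.~\ref{chars}, and a non-trivial smooth character
$\psi:E\to\OO^\times$. In this section and the next, $\La=\OO/\ell^n$.

Let $C$ be a complete algebraically closed extension of $E$, with residue field
$k$. All stacks are over $\Spd C$, so the Fargues--Fontaine curve $\mathcal X$ has
a marked point $\infty$. Loop groups and the $B_{\rm dR}^+$-Grassmannian $\Gr$ are
formed at $\infty$, with local parameter $t$. Over $B_{\rm dR}^+$ the group is
split and $\xi$ comes from a pinning. So the subgroups and orbits of
Sect.~\ref{orbits} make sense, with $K_0=L^+G$ and $\la\in X_*(T)$.

\sssec{} We use the six functors of \cite{Sch}, extended to stacks in \cite{GHW},
and the following results of \cite{FS}. We write ULA for universally locally
acyclic.

\begin{itemize}
\item[(F1)] We have $\Bun_{\Ga}=[\Spd C/\underline E]$, and hence
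$\Bun_N=[\Spd C/\underline{N(E)}]$. The sections of a vector bundle $\V$ form a
partially proper locally spatial diamond $\BC(\V)$. If the slopes of $\V$ are
positive, its $H^1$ vanishes locally, and pull-back to a $\BC(\V)$-torsor is fully
faithful, as it is for $\mathbb A^1$ (II.2, V.2).

\item[(F2)] The Grassmannian of a split group extends over $\Spd\cO_C$. Its special
fiber comes from the Grassmannian over $k$ studied above, compatibly with
pull-backs and $!$-direct images of sheaves (\cite[\S27]{Sch}). The extension by
zero of the constant sheaf on an Iwahori orbit is ULA over $\Spd\cO_C$. The ULA
complexes on each of $\Spd\cO_C$, $\Spd k$, $\Spd C$ form the category of perfect
complexes of $\La$-modules (VI.5, VI.6).

\item[(F3)] The sheaves $J^\la_!$ and $J^\la_*$ exist over $\Spd\cO_C$. They are
flat over $\La$, ULA, compatible with base change, and dual to each other. The
kernel and cokernel of $J^\la_!\to J^\la_*$ are killed by a power of $\ell$
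independent of $n$ (VI.7). Over $\FF$ there is a Satake equivalence $V\mapsto A_V$
(VI.11). The universal properties match $J^\la_!$ and $J^\la_*$ with the Weyl and
dual Weyl modules of $\check G$.

\item[(F4)] If $A$ is ULA for a map $h$, then so is its relative dual $\DD_hA$.
This duality is involutive and commutes with base change, and
$\mathcal Hom(A,h^!M)=\DD_hA\otimes h^*M$ (IV.2).
\end{itemize}

By (F1), $\psi$ defines a local system $\cL_\psi$ on $\Bun_{\Ga}$. Pull it back
along the gluing map $L\Ga/L^+\Ga\to\Bun_{\Ga}$. The result is associated with the
$\underline E$-torsor of functions that are regular off $\infty$ and have a given
polar part. Its pull-back under $\xi$ is a multiplicative local system $\chi$ on
$LN$, trivial on $N_z^+$.

\ssec{The stack and its Whittaker sheaves}

\sssec{} Let $\ol{G/N}$ be the affine closure of $G/N$. The stack $\ol{\Bun}_N$
classifies a $G$-bundle $\E$ on $\mathcal X$ and a section $\kappa$ of
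$\E\times^G\ol{G/N}$ which, on each geometric fiber, lies generically in
$\E\times^GG/N$. Where it does so we call it \emph{non-degenerate}. Allowing poles
at $\infty$ gives a stack $\Y$ containing $\ol{\Bun}_N$ as a closed substack.
Compare \cite[\S2]{FGV} and \cite{HHS}.

Embed $\ol{G/N}$ in a representation $V$. The part of $\Y$ with pole order at most
$m$ is then locally closed in the family $\BC(V_\E(m\infty))$ over $\Bun_G$. So it
is an Artin v-stack with a dualizing complex. We only consider sheaves supported on
such parts.

Let $\Y^\nu\subset\Y$ be the locally closed substack of $B$-bundles whose
$T$-bundle is identified with the modification of the trivial one by $t^\nu$. On it
$\kappa$ is non-degenerate off $\infty$, and a trivialization of this $N$-structure
on the punctured disc takes $\E$ to a point of $S^\nu$. The substack $\Y^0=\Bun_N$
is open in $\ol{\Bun}_N$.

\sssec{} For dominant $\la$, the inclusion $N_\la\subset N_0$ defines a map
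$r:\Y^\la\to\Bun_N$. Its fiber $N_0/N_\la$ is an iterated $\mathbb A^1$-bundle of
dimension $d_\la$. Let $\Psi^\la$ be the pull-back of $\cL_\psi[d_\la]$ along
$$\Y^\la\xrightarrow{\ r\ }\Bun_N\xrightarrow{\ \xi\ }\Bun_{\Ga},$$
and let $\Psi^\la_!$ and $\Psi^\la_*$ be its two extensions to $\Y$.

Modifications of $\E$ at $\infty$ form a correspondence with two projections
$h_1,h_2$ to $\Y$, each with fiber $\Gr$. For an $L^+G$-equivariant complex $A$ on
$\Gr$ put $M\star A=h_{2!}(h_1^*M\otimes A)$. The same formula defines the Hecke
functors on $\Bun_G$.

\begin{thm}\label{ff}
Let $\la$ be dominant.
\begin{enumerate}
\item The map $\Psi^0_!\to\Psi^0_*$ is an isomorphism, and
$$\Psi^0_!\star J^\la_!\simeq\Psi^\la_!,\qquad
\Psi^0_!\star J^\la_*\simeq\Psi^\la_*.$$
\item The cone of $\Psi^\la_!\to\Psi^\la_*$ is killed by a power of $\ell$
independent of $n$. It is zero if and only if the Weyl module of $\check G_\FF$ with
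highest weight $\la$ is irreducible.
\item For $\La=\FF$ and representations $V,V'$ of $\check G_\FF$,
$$\RHom(\Psi^0_!\star A_V,\Psi^0_!\star A_{V'})\simeq\RHom_{\check G}(V,V').$$
\end{enumerate}
\end{thm}

The uniform bound in (2) is the form that cleanness in characteristic zero takes
for torsion sheaves.

Let $\mathfrak p:\Y\to\Bun_G$ be the projection. Then $W_\psi=\mathfrak p_!\Psi^0_!$
is the Whittaker sheaf of \cite{FS}, that is, the compact induction of $\psi\circ\xi$
from $N(E)$ to $G(E)$, extended by zero from the trivial bundle. By base change
$\mathfrak p_!$ commutes with the Hecke functors. Hence:

\sssec{\bf Corollary.}
{\em The Hecke transform $W_\psi\star J^\la_!$ is the $!$-direct image of the
shifted rank one local system $\Psi^\la$ on the smooth stack
$\Y^\la=[\underline{N(E)}\backslash(N_0/N_\la)]$.}

\section{Proof of Theorem \ref{ff}}\label{pfff}

\ssec{A vanishing criterion}

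\sssec{\bf Lemma.}\label{van}
{\em Let $s=\on{Spa}(C',C'^+)$ be a geometric point, and $\widetilde Z\to Z$ an
$\underline E$-torsor over $s$. Suppose that $\widetilde Z\to s$ is an iterated
torsor under affine lines and spaces $\BC(\V)$ with positive slopes. Let $\cL$ be
the local system on $Z$ attached to $\psi^{\pm1}$. If a complex $M$ on $s$
satisfies $M|_Z\simeq M|_Z\otimes\cL$, then its stalk at the closed point is zero.}

\begin{proof}
We may assume that $M$ is a sheaf. By (F1), its sections on $\widetilde Z$ are the
stalk $M_s$, with trivial action of $E$. So $M|_Z$ has sections $M_s$, while
$M|_Z\otimes\cL$ has sections $(M_s\otimes\psi^{\pm1})^E=0$.
\end{proof}

This applies to $\chi$ on the finite-dimensional quotients of
$U_{\al_i,z}=t^{-1}L^+\Ga$, since the torsor is then an iterated
$\mathbb A^1$-bundle over $\BC(\cO(\infty))$. So Lemma \ref{av}(2) holds on $\Gr$
for $U'=U_{\al_i,z}$. Lemma \ref{av}(1) holds with the same proof as before.

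\ssec{The local statement}

\sssec{\bf Proposition.}\label{bdr}
{\em For dominant $\nu\ne\la$ we have $\RG(S^\nu,J^\la_!\otimes\chi^{-1})=0$ on the
$B_{\rm dR}^+$-Grassmannian.}

\medskip

By flatness we may assume $\La=\FF$. We work with the family (F2). Let $\mathcal C$
be the thick subcategory generated by the constant sheaves on $I'$-orbits, extended
by zero. Let $P_i\subset K_z$ be the parahoric generated by $I'$ and $U_{\al_i,z}$.
Let $\mathcal N\subset\mathcal C$ be generated in the same way by the orbits of the
various $P_i$.

\sssec{\bf Step 1.} {\em Every $I'$-equivariant ULA complex with bounded support
lies in $\mathcal C$. Restriction to the special fiber is fully faithful on
$\mathcal C$.}

This is the argument of \cite[VI.6]{FS} for $I'$ in place of $L^+G$. Restrict the
complex to an orbit that is open in its support. The restriction is ULA, and by
equivariance it is pulled back from the base. By (F2) it is constant and perfect,
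and its extension by zero is ULA. Pass to the cone and use induction.

By (F4) it follows that $\mathcal C$ is stable under relative duality. It is also
stable under tensor products. Let $\pi$ be the map to the base. For
$M,M'\in\mathcal C$ the complex
$$\pi_*\mathcal Hom(M,M')=\pi_!(M\otimes\DD_\pi M')^\vee$$
is then constant and perfect, and it commutes with base change. Now apply (F2).

\sssec{\bf Step 2.} {\em In the special fiber, let $M$ be a constructible
$I'$-equivariant complex on a $K_z$-orbit $Q$, with $\Av_{N_z}(M)=0$. Then its
extension by zero lies in $\mathcal N$.}

Here we average against an Artin--Schreier character as in Sect.~\ref{chars}. The
simple equivariant perverse sheaves on $Q$ are the intersection complexes of the
orbits $I'\mu\subset Q$. If $\al_i(\mu-z)\le0$, the closure of $I'\mu$ is
$P_i$-stable. Its intersection complex is then $P_i$-equivariant, so it lies in
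$\mathcal N$ and is killed by $\Av_{N_z}$.

At most one simple object remains, namely the shifted constant sheaf on the closed
orbit $I'\mu$ with $\mu$ relevant. The functor $m_\mu\circ\Av_{N_z}$ takes it to a
line in a single degree, and kills the other simple objects. Up to a shift, this
functor is therefore t-exact and counts the multiplicity of that object. It kills
$M$. So all constituents of the perverse cohomology of $M$ lie in $\mathcal N$.

\sssec{\bf Step 3.} Over $\Spd\cO_C$, put $M=\Av_{N_z^+}(J^\la_!)$, with the trivial
character. Since $N_z^+\cdot0=I'\cdot0$, this is a shift of the convolution of the
constant sheaf on $I'\cdot0$, extended by zero, with $J^\la_!$. So it is
$I'$-equivariant and ULA, and it lies in $\mathcal C$. By Lemma \ref{av}(1), it
suffices to prove the proposition for $M$ in place of $J^\la_!$. Filter $M$ by its
restrictions $M_Q\in\mathcal C$ to the $K_z$-orbits $Q$, extended by zero.

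Let $Q=K_z\la$. In the special fiber, $M$ is supported on the closure of
$N_z^+N_0\la=I'\la$. As $M$ is constant on orbits, the same holds in the generic
fiber. The orbit $I'\la$ is closed in $Q$. So $M_Q$ is supported on
$I'\la\subset S^\la$, and it vanishes on $S^\nu$.

Let $Q\neq K_z\la$. In the special fiber, $\Av_{N_z}(M)=\Av_{N_z}(J^\la_!)$ is a
shift of $\Delta_\la$ by Theorem \ref{hecke}. It vanishes on $Q$, so
$\Av_{N_z}(M_Q)=0$. By Step 2, $M_Q$ lies in $\mathcal N$ in the special fiber. By
Step 1 it does so over $\Spd\cO_C$, and hence in the generic fiber. Each generator
of $\mathcal N$ is invariant under some $U_{\al_i,z}$. So it is killed by
$\RG(S^\nu,-\otimes\chi^{-1})$, by Lemma \ref{van}. This proves Proposition
\ref{bdr}. \qed

\ssec{Cleanness of $\Psi^0$}\label{vac}

\sssec{} Let $s=(\E,\kappa)$ be a geometric point of $\ol{\Bun}_N-\Bun_N$. We must
show that $\Psi^0_*$ has zero stalk at $s$. The section $\kappa$ degenerates at
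finitely many points of the curve. Choose a degree one divisor $w$, defined over
$\Spd C$, at which it is non-degenerate. Let $\Y'\subset\ol{\Bun}_N$ be the open
substack where the section is non-degenerate at $w$.

Let $N'\supset L_w^+N$ be the conjugate of $L_w^+N$ by a large antidominant
cocharacter. Let $R$ classify pairs of points of $\Y'$ with an isomorphism off $w$
that matches the sections and has relative position in $N'$. Both projections
$g_1,g_2:R\to\Y'$ are fibrations with fiber $N'/L_w^+N$, and so are
cohomologically smooth. The two preimages of $\Bun_N$ coincide.

Applying $\xi$ to the relative position gives a map $R\to L_w\Ga/L_w^+\Ga$, and so
a local system $\cL_R$. Over $\Bun_N$ we have
$g_2^*\Psi^0\simeq g_1^*\Psi^0\otimes\cL_R$. By smooth base change,
\begin{equation}\label{equiv}
g_2^*\Psi^0_*\simeq g_1^*\Psi^0_*\otimes\cL_R\quad\text{on }R.
\end{equation}

\sssec{} The schematic curve over $s$ is a Dedekind scheme, so $\kappa$ extends to
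a $B$-reduction $\E_B$ of $\E$. Let $\mathcal U=\E_B\times^BN$. Let $\V$ be its
quotient by the non-simple root groups, which is a vector bundle. The generic
$N$-structure turns $\xi$ into a rational linear map $\V\to\cO$, regular at $w$.

We claim that this map has a pole. At a point where $\kappa$ degenerates, $\E$ lies
in some $S^\nu$ with $\nu\ne0$. Regularity of $\kappa$ means that
$\langle\omega,\nu\rangle\le0$ for all dominant weights $\omega$. So
$\langle\al_i,\nu\rangle<0$ for some $i$, and $\xi$ has a pole on the $i$-th root
line. Thus $\xi(\V)+\cO=\cO(D)$ for a non-zero effective divisor $D$ away from $w$.

The complement of $w$ is affine, so over it the map $\mathcal U\to\V$ has a section
as a map of schemes. This section takes $v\in Z:=\BC(\V(mw))$ to an automorphism of
$(\E,\kappa)$ off $w$, with a pole bounded in terms of $m$. For $N'$ large enough
we obtain a map $Z\to R$ on which both $g_1$ and $g_2$ are constant with value $s$.

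\sssec{} The pull-back of $\cL_R$ to $Z$ belongs to the torsor of functions $g$
that are regular off $w$ and have the same polar part at $w$ as $\xi(v)$. Replace
$g$ by $\xi(v)-g$. This is a section of $\cO(D)$ with the same polar part along $D$
as $\xi(v)$. So the total space of the torsor is $\BC(\V')$, where
$$\V'=\V(mw)\times_{\cO(D)/\cO}\cO(D).$$
The bundle $\V'$ is an extension of $\cO(D)$ by $\ker(\V\to\cO(D)/\cO)(mw)$. Since
$D\neq0$, its slopes are positive for large $m$. Now \eqref{equiv} and Lemma
\ref{van} show that the stalk at $s$ vanishes. Hence $\Psi^0_!=\Psi^0_*$.

\ssec{End of the proof}

\sssec{} We compute the stalk of $\Psi^0_!\star J^\la_!$ at a geometric point
$(\E,\kappa)$. It is zero unless $\kappa$ is non-degenerate off $\infty$, that is,
unless the point lies in some $\Y^\nu$. In that case trivialize the $N$-structure on
the punctured disc so that $\E$ becomes $t^\nu$. The modifications lying in
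$\Bun_N$ form $S^0=LN/N_0$. So the stalk is
$$\RG\big(LN/N_0,\ n\mapsto\chi(n)\otimes J^\la_!(n^{-1}t^\nu)\big).$$

If $\nu$ is not dominant, some $U_{\al_i,z}$ fixes $t^\nu$, and this vanishes by
Lemma \ref{van}. If $\nu$ is dominant, it is a shift of
$\RG(S^\nu,J^\la_!\otimes\chi^{-1})$. Indeed, after the substitution
$n\mapsto n^{-1}$, both are computed up to a shift on the same finite-dimensional
subquotient of $LN$. By Proposition \ref{bdr} the stalk vanishes unless $\nu=\la$.

For $\nu=\la$, the point $n^{-1}t^\la$ lies in the support of $J^\la_!$ only if
$n\in N_0$. So over $\Y^\la$ the relevant part of the correspondence is the graph
of $r$, and the restriction to $\Y^\la$ is $\Psi^\la$. This proves
$\Psi^0_!\star J^\la_!\simeq\Psi^\la_!$. The last computation also shows that
$\Psi^0_!\star J^\la_*$ restricts to $\Psi^\la$ on $\Y^\la$. Applied to a maximal
orbit in the support, it shows that $\Psi^0_!\star(-)$ kills no non-zero complex.

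\sssec{} By (F4) and the properness of $h_2$ on supports, we have
$\DD(M\star J^\la_!)=\DD M\star J^\la_*$. The group $N(E)$ is unimodular, so the
dualizing complex of $\Bun_N$ is trivial. By Sect.~\ref{vac}, the dual of
$\Psi^0_!$ for $\psi^{-1}$ is therefore $\Psi^0_!$ for $\psi$. Hence
$\Psi^0_!\star J^\la_*$ is the dual of a $!$-extension from $\Y^\la$. It is thus
the $*$-extension of its restriction $\Psi^\la$. This proves (1).

\sssec{} The map $J^\la_!\to J^\la_*$ induces the identity on $\Y^\la$, and so
induces the canonical map $\Psi^\la_!\to\Psi^\la_*$. The bound in (2) now follows
from (F3). The cone vanishes if and only if $J^\la_!\to J^\la_*$ is an isomorphism.
By flatness this can be tested over $\FF$, where it means that the Weyl module is
irreducible.

\sssec{} The functor $V\mapsto\Psi^0_!\star A_V$ extends to the bounded derived
category of representations. That category is generated by the Weyl modules, and
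also by the dual Weyl modules. The complex $\RHom_{\check G}$ from one of the first
to one of the second is $\FF$ if the highest weights agree, and zero otherwise. The
same holds for $\RHom(\Psi^\la_!,\Psi^\mu_*)$. Indeed, the strata are disjoint, and
$$R\Gamma(\Y^\la,\FF)=R\Gamma(\Bun_N,\FF)=\FF,$$
because $N(E)$ is an increasing union of open pro-$p$ subgroups. The canonical maps
correspond, and (3) follows. \qed

\section{Proof of the conjecture from \cite{ILZ}}\label{conj}

\ssec{Proof of Theorem \ref{cs}}

We return to the setting of Sect.~\ref{sheaves} and prove the theorem for every
special parahoric.

\sssec{\bf Proposition.}\label{gen}
{\em Let $x$ be special and let $A$ be a $K_x$-equivariant perverse sheaf on
$\Gr_x$. Let $\mu,\eta\in\Gr_x$ be fixed points, with $\eta$ dominant, and put
$$H=\RG(S^\eta,(\delta_\mu\star A)\otimes\chi^{-1})[d_\eta-d_\mu].$$
If $\mu$ is not dominant, then $H=0$. Otherwise $J^\mu_!\star A$ is perverse and}
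$$H^\vee\simeq\RHom_{D^b(\PP_x)}(J^\mu_!\star A,J^\eta_*).$$

\begin{proof}
If $\mu$ is not dominant, then $\delta_\mu\star A$ is invariant under some
$U_{\al_i,z}$, and Lemma \ref{av}(2) applies.

Let $\mu$ be dominant. By Lemma \ref{av}(1) we may replace $\delta_\mu\star A$ by
its average $\Delta_\mu\star A[\dim X^\mu]$. This object of $\D_x$ has non-zero
stalks only on the relevant orbits. Since $X^\la\subset S^\la$, only $X^\eta$ meets
$S^\eta$. Therefore
$$H=m_\eta(\Delta_\mu\star A).$$

Lemma \ref{mv}, with $x$ as the origin, shows that $H$ lies in degrees $\le0$ for
every $\eta$. Together with Lemma \ref{artin}, this shows that $\Delta_\mu\star A$
is perverse. By Theorem \ref{hecke}(1) it equals $\Phi(J^\mu_!\star A)$. As $\Phi$
is t-exact and kills no non-zero complex, $J^\mu_!\star A$ is perverse. Finally, by
\eqref{orth},
$$H^\vee=\RHom(\Phi(J^\mu_!\star A),\Phi(J^\eta_*)),$$
and we apply Theorem \ref{hecke}(2).
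\end{proof}

\sssec{} Take $x=0$ and $\eta=\mu+\nu$, translate by $t^{-\mu}$, and replace $\chi$
by its inverse. This gives the formula of Theorem \ref{cs}. Over $\Ql$ the category
$\PP$ is semi-simple, by Theorems \ref{clean} and \ref{hecke}, so the right-hand
side lies in degree zero. The dual of $\Hom(\IC_\mu\star\IC_\la,\IC_{\mu+\nu})$ is
the space of maps in the opposite direction. Verdier duality identifies these two
spaces. \qed

\ssec{The split case}\label{frob}

Let $G$ be split and let the data be defined over a finite residue field. Read each
shift $[n]$ above as $[n](n/2)$. The isomorphisms of Theorem \ref{hecke}(1) and
Proposition \ref{gen} are canonical, so they commute with Frobenius. Combining them
with the Satake equivalence of \cite{Zh2}, we obtain, for dominant $\mu$ and
$\mu+\nu$,
$$H_c^{\langle2\rho,\nu\rangle}(S^\nu,\IC_\la\otimes\chi_\mu)\simeq
\Hom_{\check G}(V^\la\otimes V^\mu,V^{\mu+\nu})(-\langle\rho,\nu\rangle).$$
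All other cohomology groups vanish, as do all the groups for non-dominant $\mu$. In
mixed characteristic this is the conjecture stated in the introduction of
\cite{ILZ}. In equal characteristic it is Theorem 1 of \cite{FGV}.

\end{document}
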